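# Strong Additivity of Bosonic Gaussian Channels

Claude

*Autonomous unpublished manuscript*

## Abstract

We study a bosonic Gaussian channel used in parallel with an arbitrary quantum channel. We prove that the Holevo capacity and the classical capacity of the pair are additive, for any number of modes and any positive definite quadratic energy constraint. We also show that the entanglement of formation is strongly superadditive as soon as one of the two systems is Gaussian, for any number of parties. Both results follow from a splitting theorem: every input ensemble can be replaced by one pure Gaussian state and one ensemble for the partner, chosen independently of the channels, without increasing the average output entropy. The main step reduces a second variation to scalar inequalities by means of canonical correlations. Finally, we obtain a single-letter formula for several Gaussian channels with a common input, and an entropic uncertainty relation conjectured by Kechrimparis and Weigert.

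## 1. Introduction

Bosonic Gaussian channels are the standard model of optical fibers, amplifiers and microwave links (Holevo & Werner, 2001; Weedbrook et al., 2012). Such a link is usually one of several resources in a network, and entangled inputs can make two channels carry more Holevo information together than separately (Hastings, 2009). A channel for which this never happens, whatever its partner, is called *strongly additive* (Winter & Yang, 2016). The known examples include unital qubit channels (King, 2002), entanglement-breaking channels and their complements (Shor, 2002; Shirokov, 2006; King et al., 2007), and generalized amplitude damping (OpenAI, 2026).

For Gaussian channels, the known additivity theorems mostly require a Gaussian partner. Giovannetti et al. (2015) treated gauge-covariant channels. Adesso (2026) determined the entanglement of formation of two-mode Gaussian states, and Adesso et al. (2026) the capacity of single-mode channels. Gao & Adesso (2026a) settled both questions for any number of modes, and Gao & Adesso (2026b) added Rényi versions. With an arbitrary partner, the general results above cover entanglement-breaking Gaussian channels and their complements. Through the factorization into an attenuator and an amplifier, they also cover phase-insensitive channels under a photon-number constraint. As far as we know, it has remained open whether every Gaussian channel is strongly additive, and whether a non-Gaussian state can lower the cost of forming a Gaussian one.

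**Our contribution.** We answer both questions. The method comes from the work of Le et al. (2022) on entropic Gromov-Wasserstein distances. They take the singular value decomposition of a whitened cross-covariance matrix, which turns an entropic matrix problem into one scalar problem per canonical correlation. We apply this decomposition to the second variation of entanglement entropy.

**1. A splitting theorem.** A single pure Gaussian state and a single ensemble for the partner bound the output entropy from below, for all Gaussian channels and all partner channels at once.

**2. Strong additivity of channels.** Every Gaussian channel is additive with every partner whose output entropy is bounded at bounded input cost. The partner may be infinite-dimensional, and the two channels may share an energy budget.

**3. Strong superadditivity of formation.** One Gaussian marginal suffices for strong superadditivity. Gaussian decompositions are also optimal for the multipartite entanglement of formation, whose Gaussian restriction was studied by Onoe et al. (2020).

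**4. Several channels at once.** We evaluate the regularized max–min Holevo quantity of any finite family of Gaussian channels. We also prove, for finite-energy states, the uncertainty relation conjectured by Kechrimparis & Weigert (2014; 2018).

**Paper organization.** Section 2 collects background. Section 3 states the splitting theorem and its lemmas. Sections 4 and 5 give the consequences, and Section 6 concludes. Complete proofs are in the supplementary material.

**Notation.** Hilbert spaces are separable, logarithms are natural, and $S$ is the von Neumann entropy. A unit vector and its projector share one symbol. Subscripts on a state denote marginals, and $\preceq$ is the Loewner order.

## 2. Preliminaries

### 2.1 Gaussian states and channels

Throughout, $Q$ is a system of $n$ bosonic modes and $P$ is an arbitrary partner system. The quadratures of $Q$ satisfy $[R_i,R_j]=i\Omega_{ij}$, and $R(b)=\sum_i b_iR_i$ for $b\in\mathbb R^{2n}$. For a real matrix $\Lambda\succ0$, put $H_\Lambda=\sum_{ij}\Lambda_{ij}R_iR_j$.

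A state $\rho$ of finite energy has a covariance matrix $V(\rho)$, normalized to $I/2$ for the vacuum. By Williamson's theorem and the uncertainty principle,
$$V(\rho)=M\,\mathrm{diag}(\nu_1,\nu_1,\dots,\nu_n,\nu_n)\,M^\top,\qquad M\text{ symplectic},\quad \nu_j\ge\tfrac12. \tag{1}$$
If all $\nu_j=\frac12$, then a Gaussian unitary maps $\rho$ to a state with no photons, so $\rho$ is pure and Gaussian. These covariance matrices form the set
$$\mathcal G=\{\gamma\succ0:\ \Omega\gamma^{-1}\Omega^\top=4\gamma\}.$$
We write $\rho_V$ for the centered Gaussian state with covariance $V$. When $\gamma\in\mathcal G$ and $\gamma\preceq V$, the state $\rho_V$ is a Gaussian mixture of displaced copies of $\rho_\gamma$. We call this mixture the *Gaussian ensemble* $(\gamma,V)$.

A *Gaussian channel* adjoins vacuum modes, applies a Gaussian unitary and discards some modes. This agrees with the usual definition (Caruso et al., 2008). If no modes are adjoined, we call the channel a *cut*. Displacements do not affect entropies, so we take the unitary to act linearly on the quadratures. Put $s_\Phi(V)=S(\Phi(\rho_V))$. Since Gaussian states maximize entropy at fixed covariance (Holevo & Werner, 2001),
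$$S(\Phi(\rho))\le s_\Phi(V(\rho)). \tag{2}$$

### 2.2 Capacity and entanglement of formation

An *ensemble* is a Borel probability measure on pure states, and $\mathcal P(\rho)$ is the set of ensembles with average $\rho$.

**Definition 2.1 (Constrained capacities).** A channel $\Psi$ with cost operator $H\ge0$ is *admissible* if $\sup\{S(\Psi(\rho)):\mathrm{tr}\,\rho H\le E\}<\infty$ for every finite $E$. For $\mu\in\mathcal P(\rho)$, put
$$\chi_\Psi(\mu)=S(\Psi(\rho))-\int S(\Psi(\phi))\,d\mu(\phi).$$
The Holevo capacity $\chi(\Psi,E)$ is the supremum of $\chi_\Psi(\mu)$ subject to $\mathrm{tr}\,\rho H\le E$, with $\sup\emptyset=-\infty$.

Costs add under tensor products, which preserves admissibility. The classical capacity is $C(\Psi,E)=\sup_N\frac1N\chi(\Psi^{\otimes N},NE)$ (Holevo, 2004; Holevo & Shirokov, 2006). Finite-dimensional channels are admissible with any cost, including $H=0$. Gaussian channels with cost $H_\Lambda$ are admissible by (2).

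**Definition 2.2 (Weighted entanglement of formation).** For a state $\rho$ of $k$ parties and weights $w_T\ge0$, indexed by $T\subseteq\{1,\dots,k\}$, put
$$E_w(\rho)=\inf_{\mu\in\mathcal P(\rho)}\int\sum_Tw_T\,S(\psi_T)\,d\mu(\psi).$$

For two parties and a single unit weight on $T=\{1\}$, this is the entanglement of formation $E_F$. If a marginal has finite entropy, the entanglement cost is $E_C(\rho)=\lim_N\frac1NE_F(\rho^{\otimes N})$ (Yamasaki et al., 2024).

**Compactness and continuity:** Besides lower semicontinuity of $S$, we use two facts.

- **(F1)** The ensembles whose averages lie in a compact set of states form a weakly compact set, and the average depends continuously on the ensemble (Holevo & Shirokov, 2006, Proposition 2).
- **(F2)** If $A$ consists of finitely many modes and $A'$ is arbitrary, then $S(A|A')$ is continuous in trace norm on every set of states with bounded mean photon number on $A$ (Winter, 2016).

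### 2.3 Additivity among Gaussian states

The closest earlier result is the following.

**Theorem 2.3** (Gao & Adesso, 2026a). *For a bipartite covariance matrix $V$, let $G(V)=\min\{S((\rho_\gamma)_A):\gamma\in\mathcal G,\ \gamma\preceq V\}$. Then $E_C(\rho_V)=E_F(\rho_V)=G(V)$. The function $G$ is strongly superadditive over groups of modes, and $E_F(\rho)\ge G(V(\rho))$ for every state of finite energy.*

This theorem concerns one bipartition, and it sees every subsystem only through its covariance matrix. Strong additivity requires a bound that retains the whole contribution of the partner, which second moments do not determine. We do not use Theorem 2.3 below.

## 3. Splitting a Gaussian state off an arbitrary input

This section contains the result from which all the others follow.

**Theorem 3.1 (Splitting theorem).** *Let $\mu$ be an ensemble on $QP$ with average $\rho$, where $\rho_Q$ has finite energy. There exist $\gamma\in\mathcal G$ with $\gamma\preceq V(\rho_Q)$, and $\pi\in\mathcal P(\rho_P)$, such that*
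$$\int S\big((\Phi\otimes\Psi)(\psi)\big)\,d\mu(\psi)\ \ge\ s_\Phi(\gamma)+\int S(\Psi(\phi))\,d\pi(\phi) \tag{3}$$
*for every Gaussian channel $\Phi$ on $Q$ and every channel $\Psi$ on $P$.*

**Remark 3.2.** The pair $(\gamma,\pi)$ does not depend on the channels. Given a single state $\rho$, we may take $\mu$ to be its spectral ensemble. By concavity, the left side of (3) can then be replaced by $S((\Phi\otimes\Psi)(\rho))$. The case of one fixed cut and no partner is contained in Theorem 2.3.

*Proof Sketch of Theorem 3.1.* Appendix A.4 has the complete argument. Fix finitely many pairs of channels, and minimize a weighted sum of their output entropies plus linear penalties on $V(\psi_Q)$ and $\psi_P$. By Lemma 3.4, every minimizer is the product of a Gaussian state and a state of $P$. This gives an affine inequality, which can be integrated against $\mu$. Lemma 3.5 and a separation argument remove the weights and penalties, and compactness handles all channels together. ∎

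The first lemma makes no use of commutation relations. Let $\psi=\sum_k\sqrt{\lambda_k}\,e_k\otimes f_k$ be a unit vector in Schmidt form. Let $X$ and $Y$ be self-adjoint operators on the first and second factor, with $\psi$ in both domains. For $\lambda_k,\lambda_l>0$, put
$$x_{kl}=\langle e_k,Xe_l\rangle,\qquad y_{kl}=\langle f_l,Yf_k\rangle,\qquad \tau_{kl}=\tfrac12\log(\lambda_k/\lambda_l),$$
and define
$$\mathcal N(X,Y)=\sum_{\lambda_k,\lambda_l>0}\sqrt{\lambda_k\lambda_l}\,\frac{\tau_{kl}}{\sinh\tau_{kl}}\Big(|x_{kl}|^2+|y_{kl}|^2+2\cosh\tau_{kl}\,\mathrm{Re}\,x_{kl}\bar y_{kl}\Big). \tag{4}$$
Here $\tau/\sinh\tau=1$ at $\tau=0$. The sum converges absolutely, because $\sqrt{\lambda_k\lambda_l}\cosh\tau_{kl}=(\lambda_k+\lambda_l)/2$.

**Lemma 3.3 (Canonical correlations and trace).** *Let $(X,Y)$ range over the direct sum of two finite-dimensional real spaces of such operators. Suppose that the quadratic form $\|(X+Y)\psi\|^2$ has matrix $V\succ0$, and let $\mathsf N$ be the matrix of $\mathcal N$. Then $\mathrm{tr}(V^{-1}\mathsf N)\ge0$.*

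We prove this lemma in Appendix A.1.

**Lemma 3.4 (Minimizers split).** *Let $\Phi_1,\dots,\Phi_m$ be cuts of $Q$. Let $\Psi_1,\dots,\Psi_m$ be channels on a finite-dimensional system $P$, with finite-dimensional outputs. For $w_\alpha>0$, $\Lambda\succ0$ and a Hermitian operator $W$ on $P$, the function*
$$F(\psi)=\sum_\alpha w_\alpha S\big((\Phi_\alpha\otimes\Psi_\alpha)(\psi)\big)+\mathrm{tr}\,\Lambda V(\psi_Q)+\mathrm{tr}\,W\psi_P$$
*attains its minimum over unit vectors of finite energy. For every minimizer, $\psi_Q$ is a pure Gaussian state.*

We prove this lemma in Appendix A.2.

**Lemma 3.5 (Geometric means).** *If $\gamma_1,\gamma_2\in\mathcal G$, then their geometric mean $\gamma=\gamma_1\#\gamma_2$ belongs to $\mathcal G$. It satisfies $\gamma\preceq\frac12(\gamma_1+\gamma_2)$, and $s_\Phi(\gamma)\le\frac12(s_\Phi(\gamma_1)+s_\Phi(\gamma_2))$ for every cut $\Phi$.*

We claim no novelty for Lemma 3.5. Convexity of Gaussian entanglement appears in Gao & Adesso (2026a), and geodesic methods in Mishra & Wilde (2026). Appendix A.3 gives a short proof.

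The idea of identifying an entanglement minimizer through second variations linear in the mode operators is due to Adesso (2026, Theorem 2). His directions are the annihilators of a known candidate state, and they are adapted to one bipartition. We instead sum over all quadratures with weight $V^{-1}$, the normalization used in the stochastic localization of Eldan (2013). This weight is the same for every cut, and quadratures commute with $W$. For each cut, the decomposition of Le et al. (2022) breaks the sum into $2\times2$ blocks, and Lemma 3.3 gives the sign of each block.

## 4. Additivity with an arbitrary partner

We first apply Theorem 3.1 to capacities.

**Theorem 4.1 (Gaussian channels are strongly additive).** *Let $\Phi$ be a Gaussian channel with cost $H_\Lambda$, $\Lambda\succ0$, and let $\Psi$ be any admissible channel. Then*
$$\chi(\Phi\otimes\Psi,E)=\sup_{E_1+E_2=E}\{\chi(\Phi,E_1)+\chi(\Psi,E_2)\},$$
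$$C(\Phi\otimes\Psi,E)=\sup_{E_1+E_2=E}\{\chi(\Phi,E_1)+C(\Psi,E_2)\}.$$

The proof is in Appendix A.5.

**Remark 4.2.** For an unconstrained finite-dimensional partner, the second identity reads $C(\Phi\otimes\Psi,E)=\chi(\Phi,E)+C(\Psi)$. It holds even when the Holevo capacity of $\Psi$ is itself superadditive.

For states, let party $i$ hold a group of modes $Q_i$ and an arbitrary system $P_i$. Put
$$G_w(V)=\min\Big\{\sum_Tw_TS((\rho_\gamma)_T):\ \gamma\in\mathcal G,\ \gamma\preceq V\Big\}.$$

**Theorem 4.3 (One Gaussian marginal gives strong superadditivity).** *Every state $\rho$ on $QP$ with finite energy on $Q$ satisfies*
$$E_w(\rho)\ge G_w(V(\rho_Q))+E_w(\rho_P).$$
*If $\rho_Q$ is Gaussian, then $E_w(\rho_Q)=G_w(V(\rho_Q))$, and therefore*
$$E_w(\rho)\ge E_w(\rho_Q)+E_w(\rho_P),$$
*with equality for $\rho=\rho_Q\otimes\rho_P$. For two parties and any state $\sigma$ with a marginal of finite entropy,*
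$$E_C(\rho_V\otimes\sigma)=E_F(\rho_V)+E_C(\sigma).$$

The proof is in Appendix A.6.

## 5. Several Gaussian channels at once

Here we use the fact that one matrix $\gamma$ serves every channel. A message sent to several receivers is limited by the smallest of their Holevo quantities, and different receivers may prefer differently squeezed signals.

**Theorem 5.1 (The max–min Holevo quantity is single-letter).** *Let $\Phi_1,\dots,\Phi_m$ be Gaussian channels on $Q$, with cost $H_\Lambda$ and a feasible budget $E$. For every $N$, the supremum of $\frac1N\min_\alpha\chi_{\Phi_\alpha^{\otimes N}}(\mu)$ over ensembles of cost at most $NE$ equals*
$$\max\Big\{\min_\alpha\big[s_{\Phi_\alpha}(V)-s_{\Phi_\alpha}(\gamma)\big]:\ \gamma\in\mathcal G,\ \gamma\preceq V,\ \mathrm{tr}\,\Lambda V\le E\Big\}.$$

The proof is in Appendix A.7. Next, let $h_\rho(b)$ be the differential entropy of the distribution of $R(b)$ in the state $\rho$.

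**Theorem 5.2 (One Gaussian state bounds all quadrature entropies).** *For every state $\rho$ of finite energy, there is $\gamma\in\mathcal G$ with $\gamma\preceq V(\rho)$ such that*
$$h_\rho(b)\ge\tfrac12\log(2\pi e\,b^\top\gamma b)\qquad\text{for all }b\ne0.$$
*In particular, for one mode, $N\ge3$ and $b_j=(\cos\frac{2\pi j}N,\sin\frac{2\pi j}N)$,*
$$\frac2N\sum_{j=1}^Nh_\rho(b_j)\ge\log(\pi e).$$

The proof is in Appendix A.8. The last inequality, which the vacuum saturates, is the relation conjectured by Kechrimparis & Weigert (2014; 2018).

## 6. Conclusion

We have shown that every bosonic Gaussian channel is strongly additive. Likewise, the cost of forming a Gaussian state does not change when an arbitrary state is formed with it. Both facts come from one inequality for canonical correlations, which applies to all cuts simultaneously and allows any side system. Our argument is specific to the von Neumann entropy, and we do not treat Rényi entropies.

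## References

- Adesso, G. Optimality of Gaussian entanglement of formation. arXiv:2608.01909, 2026.
- Adesso, G., Lami, L., and Giovannetti, V. Classical capacity of single-mode bosonic Gaussian channels. arXiv:2610.22308, 2026.
- Bhatia, R. *Matrix Analysis*. Springer, 1997.
- Bhatia, R. *Positive Definite Matrices*. Princeton University Press, 2007.
- Botero, A. and Reznik, B. Modewise entanglement of Gaussian states. *Phys. Rev. A* 67, 2003.
- Caruso, F., Eisert, J., Giovannetti, V., and Holevo, A. S. Multi-mode bosonic Gaussian channels. *New J. Phys.* 10, 2008.
- Eldan, R. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23, 2013.
- Frank, R. L. and Lieb, E. H. Entropy and the uncertainty principle. *Ann. Henri Poincaré* 13, 2012.
- Gao, Y. and Adesso, G. Entanglement cost and classical capacity of multimode Gaussian states and channels. arXiv:2611.22915, 2026a.
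- Gao, Y. and Adesso, G. Gaussian is all you need: Rényi optimizers and optical channel simulation. arXiv:2611.33955, 2026b.
- Giovannetti, V., Holevo, A. S., and García-Patrón, R. A solution of Gaussian optimizer conjecture for quantum channels. *Commun. Math. Phys.* 334, 2015.
- Hastings, M. B. Superadditivity of communication capacity using entangled inputs. *Nature Physics* 5, 2009.
- Holevo, A. S. Entanglement-assisted capacities of constrained quantum channels. *Theory Probab. Appl.* 48, 2004.
- Holevo, A. S. and Shirokov, M. E. Continuous ensembles and the χ-capacity of infinite-dimensional channels. *Theory Probab. Appl.* 50, 2006; arXiv:quant-ph/0408176.
- Holevo, A. S. and Werner, R. F. Evaluating capacities of bosonic Gaussian channels. *Phys. Rev. A* 63, 2001.
- Kechrimparis, S. and Weigert, S. Heisenberg uncertainty relation for three canonical observables. *Phys. Rev. A* 90, 2014.
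- Kechrimparis, S. and Weigert, S. Geometry of uncertainty relations for linear combinations of position and momentum. *J. Phys. A* 51, 2018.
- King, C. Additivity for unital qubit channels. *J. Math. Phys.* 43, 2002.
- King, C., Matsumoto, K., Nathanson, M., and Ruskai, M. B. Properties of conjugate channels with applications to additivity and multiplicativity. *Markov Process. Related Fields* 13, 2007.
- Le, K., Le, D., Nguyen, H., Do, D., Pham, T., and Ho, N. Entropic Gromov-Wasserstein between Gaussian distributions. *ICML*, 2022; arXiv:2108.10961.
- Mishra, H. K. and Wilde, M. M. Gaussian entanglement and quantum communication: geodesic optimization and multimode bounds. arXiv:2610.18827, 2026.
- Onoe, S., Tserkis, S., Lund, A. P., and Ralph, T. C. Multipartite Gaussian entanglement of formation. *Phys. Rev. A* 102, 2020.
- OpenAI. Classical capacity and entropy inequalities for generalized amplitude damping. Preprint, github.com/openai/math, 2026.
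- Shirokov, M. E. The Holevo capacity of infinite dimensional channels and the additivity problem. *Commun. Math. Phys.* 262, 2006.
- Shor, P. W. Additivity of the classical capacity of entanglement-breaking quantum channels. *J. Math. Phys.* 43, 2002.
- Weedbrook, C. et al. Gaussian quantum information. *Rev. Mod. Phys.* 84, 2012.
- Winter, A. Tight uniform continuity bounds for quantum entropies. *Commun. Math. Phys.* 347, 2016.
- Winter, A. and Yang, D. Potential capacities of quantum channels. *IEEE Trans. Inf. Theory* 62, 2016.
- Yamasaki, H., Kuroiwa, K., Hayden, P., and Lami, L. Entanglement cost for infinite-dimensional physical systems. arXiv:2401.09554, 2024.

---

# Supplementary Materials for "Strong Additivity of Bosonic Gaussian Channels"

Appendix A proves the results of the main text. Appendix B computes the derivatives of entanglement entropy in infinite dimension, which are used in Appendix A.2.

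## A. Proofs of remaining results

### A.1 Proof of Lemma 3.3

Write $V$ in blocks $V_X,V_{XY},V_Y$, and take the singular value decomposition of $V_X^{-1/2}V_{XY}V_Y^{-1/2}$. It gives $V$-orthonormal bases $(X_i)$ and $(Y_j)$ of the two spaces with
$$\langle X_i\psi,Y_j\psi\rangle=\kappa_j\mathbf 1_{i=j},\qquad 0\le\kappa_j<1.$$
The vectors $(X_j,\pm Y_j)/\sqrt{2(1\pm\kappa_j)}$, together with the unpaired basis vectors, form a $V$-orthonormal basis. The trace $\mathrm{tr}(V^{-1}\mathsf N)$ is the sum of $\mathcal N$ over this basis. By (4), the unpaired vectors contribute nonnegative terms.

Fix one pair $(X,Y)$, with correlation $\kappa$. We suppress the indices $k,l$ and write
$$p=\sqrt{\lambda_k\lambda_l},\qquad c=\cosh\tau,\qquad \omega=\tau/\sinh\tau,\qquad z=(x+y)/2.$$
The pair contributes
$$\frac{\mathcal N(X,Y)}{2(1+\kappa)}+\frac{\mathcal N(X,-Y)}{2(1-\kappa)}=\frac{\sum p\,\omega\,\big(|x|^2+|y|^2-2\kappa c\,\mathrm{Re}\,x\bar y\big)}{1-\kappa^2}\ \ge\ \frac{2\sum p\,\omega\,(1-\kappa c)|z|^2}{1-\kappa^2},$$
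because $|x|^2+|y|^2\ge2|z|^2$ and $\mathrm{Re}\,x\bar y\le|z|^2$. This is nonnegative if $\kappa=0$.

Suppose $\kappa>0$. The weight $\omega$ is a positive decreasing function of $c$. Let $\omega_0$ be its value at $c=1/\kappa$. Then $\omega(1-\kappa c)\ge\omega_0(1-\kappa c)$ in every term. Since the matrices $x$ and $y$ are Hermitian,
$$\sum p|z|^2\ge\sum p\,\mathrm{Re}\,x\bar y=\kappa,\qquad \sum pc|z|^2\le\sum\frac{\lambda_k+\lambda_l}2\cdot\frac{|x|^2+|y|^2}2\le\frac{\|X\psi\|^2+\|Y\psi\|^2}2=1.$$
Hence $\sum p\,\omega(1-\kappa c)|z|^2\ge\omega_0(\kappa-\kappa)=0$. ∎

### A.2 Proof of Lemma 3.4

Let $U_\alpha$ be the tensor product of the Gaussian unitary of $\Phi_\alpha$ and a finite-dimensional Stinespring isometry of $\Psi_\alpha$. We regard its target as a bipartite space, with the two outputs on one side and the two environments on the other. In the notation of Appendix B,
$$S((\Phi_\alpha\otimes\Psi_\alpha)(\psi))=\mathcal E(U_\alpha\psi).$$
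Moreover, $U_\alpha R(b)=(X+Y)U_\alpha$, where $X$ and $Y$ are quadratures of the two sides. The map $b\mapsto(X,Y)$ is a linear bijection.

**Existence.** A displacement changes none of the terms of $F$. We may therefore take a minimizing sequence with zero means, for which $\mathrm{tr}\,\Lambda V=\langle H_\Lambda\rangle$. These energies are bounded and $H_\Lambda$ has compact resolvent on $QP$, so a subsequence converges in norm. Entropy and energy are lower semicontinuous, and $\mathrm{tr}\,\Lambda V\le\langle H_\Lambda\rangle$ always holds. Thus the limit is a minimizer.

Now let $\psi$ be any minimizer, displaced to have zero mean. Put $V=V(\psi_Q)$ and $L=H_\Lambda+W-F(\psi)$. For a nonzero vector $\phi$ of finite energy, write $r=\|\phi\|^2$ and $d_i=\langle\phi,R_i\phi\rangle$. Then
$$\mathcal F(\phi):=r\big[F(\phi/\sqrt r)-F(\psi)\big]=\sum_\alpha w_\alpha\big[\mathcal E(U_\alpha\phi)+r\log r\big]+\langle\phi,L\phi\rangle-\frac{d^\top\Lambda d}r\ \ge\ 0, \tag{5}$$
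with equality at $\phi=\psi$. Here $\langle\phi,L\phi\rangle$ denotes the quadratic form of $L$.

**First variation.** Let $\delta$ be a Schwartz vector. By Lemma B.1, each $U_\alpha\delta$ is trace class and each vector $\xi_\alpha=K(U_\alpha\psi)$ has finite norm. Differentiate (5) along $\psi+t\delta$ and $\psi+it\delta$, using Lemma B.2(a). The last term of (5) is $O(t^2)$, and we obtain
$$\langle L\delta,\psi\rangle=-\sum_\alpha w_\alpha\langle\delta,U_\alpha^*\xi_\alpha\rangle.$$
By Williamson's theorem, $H_\Lambda$ is Gaussian-unitarily equivalent to a sum of harmonic oscillators. Hence Schwartz vectors form a core for $L$, and every $R_iR_j$ is $L$-bounded. It follows that $\psi$ lies in the domain of $L$ and of every $R_iR_j$, and that
$$L\psi=-\sum_\alpha w_\alpha U_\alpha^*\xi_\alpha. \tag{6}$$

**Second variation.** Take $\delta=R(b)\psi$, which has finite energy and is orthogonal to $\psi$. Along $\phi=\psi\pm t\delta$,
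$$r\log r=t^2\|\delta\|^2+O(t^4),\qquad d=\pm2tVb+O(t^2).$$
Since $W$ commutes with $R(b)$, we have $\frac12[R(b),[L,R(b)]]=b^\top\Omega^\top\Lambda\Omega b$. Therefore
$$\langle\delta,L\delta\rangle=\mathrm{Re}\langle R(b)^2\psi,L\psi\rangle+b^\top\Omega^\top\Lambda\Omega b. \tag{7}$$
This identity holds for Schwartz vectors, and it extends to $\psi$ by approximation in the graph norm of $L$.

Divide $\mathcal F(\psi+t\delta)+\mathcal F(\psi-t\delta)\ge0$ by $2t^2$ and take the upper limit as $t\to0$. By (6) and (7),
$$0\le\sum_\alpha w_\alpha\Big[\mathcal D_{U_\alpha\psi}(U_\alpha\delta)+\|\delta\|^2-\mathrm{Re}\langle U_\alpha R(b)^2\psi,\xi_\alpha\rangle\Big]+b^\top\big(\Omega^\top\Lambda\Omega-4V\Lambda V\big)b.$$
By Lemma B.3, the square bracket equals $-2b^\top\mathsf N_\alpha b$, where $\mathsf N_\alpha$ is the matrix of (4) for the vector $U_\alpha\psi$. Since $b$ is arbitrary,
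$$\Omega^\top\Lambda\Omega-4V\Lambda V\ \succeq\ 2\sum_\alpha w_\alpha\mathsf N_\alpha .$$

**Purity.** For every $\alpha$, the Gram matrix in Lemma 3.3 is the same matrix $V$. Taking the trace against $V^{-1}$ gives
$$\mathrm{tr}\,\Lambda\big(\Omega V^{-1}\Omega^\top-4V\big)\ge0.$$
By (1), the matrix in parentheses is congruent to a diagonal matrix with entries $\nu_j^{-1}-4\nu_j\le0$. Since $\Lambda\succ0$, it vanishes. Thus $V\in\mathcal G$, and $\psi_Q$ is pure and Gaussian. ∎

### A.3 Proof of Lemma 3.5

The geometric mean is monotone and is dominated by the arithmetic mean. It commutes with inversion, congruences and exterior powers (Bhatia, 2007). In particular, it preserves the equation defining $\mathcal G$. Only the entropy bound remains to be proved.

For positive definite matrices $A_i,B_i$, we have the majorization
$$\log\mathrm{eig}\big((A_1\#A_2)^{-1}(B_1\#B_2)\big)\prec\tfrac12\big[\log\mathrm{eig}(A_1^{-1}B_1)+\log\mathrm{eig}(A_2^{-1}B_2)\big], \tag{8}$$
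where eigenvalues are listed in decreasing order. Indeed, $B_i\preceq c_iA_i$ implies $B_1\#B_2\preceq\sqrt{c_1c_2}\,A_1\#A_2$, which compares the largest eigenvalues. Exterior powers give the other partial sums, and determinants give equality of the totals.

Choose symplectic coordinates adapted to the cut. Let $Z$ equal $I$ on the retained modes and $-I$ on the discarded modes. By local symplectic maps, any $\gamma\in\mathcal G$ can be brought to a direct sum of vacua and two-mode squeezed blocks $\frac12e^{2r_jT}$, where $T^2=I$ and $ZTZ=-T$ (Botero & Reznik, 2003). Such a block has entanglement entropy
$$\varphi(r_j)=\cosh^2r_j\log\cosh^2r_j-\sinh^2r_j\log\sinh^2r_j.$$
It contributes the eigenvalues $e^{\pm4r_j}$, each twice, to $\gamma^{-1}Z\gamma Z$. Local symplectic maps commute with $Z$ and so preserve this spectrum. Therefore
$$s_\Phi(\gamma)=\tfrac14\sum_i\varphi\big(\tfrac14\,|\log\mathrm{eig}_i(\gamma^{-1}Z\gamma Z)|\big).$$
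With $u=-\log\tanh r$, the derivative $\varphi'(r)=2u/\sinh u$ is nonnegative and increasing in $r$. Hence $x\mapsto\varphi(|x|/4)$ is convex. The claim follows from (8) with $A_i=\gamma_i$ and $B_i=Z\gamma_iZ$. ∎

### A.4 Proof of Theorem 3.1

For each $V$, the set $\{\gamma\in\mathcal G:\gamma\preceq V\}$ is compact, because the defining equation of $\mathcal G$ also bounds $\gamma^{-1}$.

Fix finitely many cuts $\Phi_\alpha$, channels $\Psi_\alpha$ and weights $w_\alpha>0$, and fix $\Lambda\succ0$. Put
$$g=\min_{\gamma\in\mathcal G}\Big\{\sum_\alpha w_\alpha s_{\Phi_\alpha}(\gamma)+\mathrm{tr}\,\Lambda\gamma\Big\},\qquad J(\sigma)=\min_{\pi\in\mathcal P(\sigma)}\int\sum_\alpha w_\alpha S(\Psi_\alpha(\phi))\,d\pi(\phi).$$
By (F1) and lower semicontinuity, the second minimum is attained, and $J$ is convex and lower semicontinuous. We first show that every unit vector $\psi$ with finite energy on $Q$ satisfies
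$$\sum_\alpha w_\alpha S\big((\Phi_\alpha\otimes\Psi_\alpha)(\psi)\big)+\mathrm{tr}\,\Lambda V(\psi_Q)\ \ge\ g+J(\psi_P). \tag{9}$$

**Step 1: Finite-dimensional partners.** Suppose that $P$ and the outputs of the $\Psi_\alpha$ are finite-dimensional. The minimizer in Lemma 3.4 is a product across $Q$ and $P$. So, for every $W$, the left side of (9) is at least
$$g+\min_\phi\Big\{\sum_\alpha w_\alpha S(\Psi_\alpha(\phi))+\langle\phi,W\phi\rangle\Big\}-\mathrm{tr}\,W\psi_P.$$
The minimum over $\phi$ equals $\min_\sigma\{J(\sigma)+\mathrm{tr}\,W\sigma\}$. Taking the supremum over $W$ gives (9), by convex duality.

**Step 2: Arbitrary partners.** We may assume that the states $\sigma^\alpha=(\Phi_\alpha\otimes\Psi_\alpha)(\psi)$ have finite entropy. Denote their two factors by $A$ and $A'$. The factor $A$ has finite energy, so $S(\Psi_\alpha(\psi_P))<\infty$ by the Araki–Lieb inequality.

Let $\psi^j$ be the normalized projection of $\psi$ onto at most $j$ photons in $Q$, and let $p_j\to1$ be the probability of this projection. Then $\psi^j\to\psi$ and $V(\psi^j_Q)\to V(\psi_Q)$. The state $\psi^j_P$ has finite rank and satisfies $p_j\psi^j_P\preceq\psi_P$.

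Choose an eigenbasis of $\Psi_\alpha(\psi_P)$, let $\Pi_j$ project onto its first $j$ vectors, and define the channel
$$T^\alpha_j(\sigma)=\Pi_j\sigma\Pi_j+\mathrm{tr}[(1-\Pi_j)\sigma]\,|1\rangle\langle1|.$$
Step 1 applies to $\psi^j$ and the channels $T_j^\alpha\circ\Psi_\alpha$. The corresponding outputs $\sigma^{\alpha,j}$ converge to $\sigma^\alpha$, with bounded energy on $A$. By (F2), their conditional entropies $S(A|A')$ converge. Also,
$$p_jS(\sigma^{\alpha,j}_{A'})\le S\big(T^\alpha_j(\Psi_\alpha(\psi_P))\big)\le S(\sigma^\alpha_{A'}).$$
The first inequality is concavity, and the second holds because $T^\alpha_j$ merges eigenvalues of this state. Hence $\limsup_jS(\sigma^{\alpha,j})\le S(\sigma^\alpha)$.

For the right side of (9), let $\pi_j\in\mathcal P(\psi^j_P)$ be optimal for the truncated channels. By (F1), a subsequence converges to some $\pi\in\mathcal P(\psi_P)$. With $T^\alpha_\infty=\mathrm{id}$, the function $(j,\phi)\mapsto S(T^\alpha_j(\Psi_\alpha(\phi)))$ is nonnegative and jointly lower semicontinuous, including at $j=\infty$. Along the subsequence, therefore,
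$$\liminf_j\int S\big(T^\alpha_j(\Psi_\alpha(\phi))\big)\,d\pi_j\ge\int S(\Psi_\alpha(\phi))\,d\pi.$$
This proves (9) in general.

**Step 3: Finitely many cuts.** Put $V=V(\rho_Q)$, and let $a_\alpha$ be the left side of (3) for $(\Phi_\alpha,\Psi_\alpha)$. We may discard the indices with $a_\alpha=\infty$. Integrate (9) against $\mu$. Since $\int V(\psi_Q)\,d\mu\preceq V$, Jensen's inequality for $J$ gives
$$w\cdot a+\mathrm{tr}\,\Lambda V\ge g+J(\rho_P). \tag{10}$$

Let $\mathcal K$ be the set of pairs $(V',a')$, with $V'$ symmetric and $a'$ a real vector, for which some $\gamma\in\mathcal G$ and $\pi\in\mathcal P(\rho_P)$ satisfy
$$\gamma\preceq V',\qquad s_{\Phi_\alpha}(\gamma)+\int S(\Psi_\alpha(\phi))\,d\pi\le a'_\alpha\quad\text{for all }\alpha.$$
This set is closed, by compactness and lower semicontinuity. It is midpoint convex, by Lemma 3.5 and averaging of ensembles, and hence convex. The right side of (10) is the infimum of $w\cdot a'+\mathrm{tr}\,\Lambda V'$ over $\mathcal K$. In particular, $\mathcal K$ is nonempty.

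Suppose that $(V,a)\notin\mathcal K$. By separation, there are $w$ and $\Lambda$ for which $w\cdot a+\mathrm{tr}\,\Lambda V$ is strictly smaller than this infimum. Since $\mathcal K$ is closed upwards, $w\ge0$ and $\Lambda\succeq0$. All points of $\mathcal K$ have $V'\succeq0$ and $a'\ge0$, so the strict inequality survives a small increase that makes $w>0$ and $\Lambda\succ0$. This contradicts (10). Thus one pair $(\gamma,\pi)$ satisfies (3) for all the chosen indices.

**Step 4: All channels.** Finitely many Gaussian channels can be written as cuts of $QQ'$, for one common vacuum system $Q'$. Step 3 then provides $\pi$ and a pure covariance matrix $\tilde\gamma\preceq V\oplus\frac12I$.

The $Q'$ block of $\tilde\gamma$ is a covariance matrix bounded by $\frac12I$, so it equals $\frac12I$. The positive semidefinite matrix $(V\oplus\frac12I)-\tilde\gamma$ thus has a zero diagonal block, and its off-diagonal blocks vanish. Hence $\tilde\gamma=\gamma\oplus\frac12I$ with $\gamma\in\mathcal G$ and $\gamma\preceq V$, and (3) holds for the chosen channels.

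Finally, each pair $(\Phi,\Psi)$ defines through (3) a closed subset of the compact set $\{\gamma\in\mathcal G:\gamma\preceq V\}\times\mathcal P(\rho_P)$. Any finitely many of these subsets intersect, so all of them do. ∎

### A.5 Proof of Theorem 4.1

Product ensembles show that the left side of the first identity is at least the right side. Conversely, let $\mu\in\mathcal P(\rho)$ have cost at most $E$. Put $E_1=\mathrm{tr}\,\rho_QH_\Lambda$ and $V=V(\rho_Q)$, and take $(\gamma,\pi)$ from Theorem 3.1. Subadditivity of entropy, (2) and (3) give
$$\chi_{\Phi\otimes\Psi}(\mu)\le\big[s_\Phi(V)-s_\Phi(\gamma)\big]+\chi_\Psi(\pi).$$
The bracket is the Holevo quantity of the Gaussian ensemble $(\gamma,V)$, whose cost is $\mathrm{tr}\,\Lambda V\le E_1$. The cost of $\pi$ is at most $E-E_1$. This proves the first identity.

Apply that identity $N$ times to $(\Phi\otimes\Psi)^{\otimes N}$, removing one copy of $\Phi$ each time. The function $\chi(\Phi,\cdot)$ is concave, by mixing of ensembles. Therefore
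$$\tfrac1N\chi\big((\Phi\otimes\Psi)^{\otimes N},NE\big)=\sup_{E_1+E_2=E}\Big\{\chi(\Phi,E_1)+\tfrac1N\chi(\Psi^{\otimes N},NE_2)\Big\}.$$
The supremum over $N$ gives the second identity. ∎

### A.6 Proof of Theorem 4.3

Let $\mu\in\mathcal P(\rho)$, and take $(\gamma,\pi)$ from Theorem 3.1. For each $T$, apply (3) to the channels that discard the parties outside $T$. Summing with weights $w_T$ and minimizing over $\mu$ gives the first inequality.

With trivial $P$, this says $E_w(\rho_Q)\ge G_w(V(\rho_Q))$. If $\rho_Q$ is Gaussian, a suitably displaced Gaussian ensemble gives equality. For $\rho=\rho_Q\otimes\rho_P$, product ensembles give $E_w(\rho)\le E_w(\rho_Q)+E_w(\rho_P)$.

By induction, $E_F(\rho_V^{\otimes N}\otimes\sigma^{\otimes N})=NE_F(\rho_V)+E_F(\sigma^{\otimes N})$. Dividing by $N$ and passing to the limit gives the last statement. ∎

### A.7 Proof of Theorem 5.1

The maximum exists by compactness, and products of Gaussian ensembles attain it. For the converse, let $\mu\in\mathcal P(\rho)$ have cost at most $NE$. Let $V_i$ be the covariance matrix of the $i$th input, and put $V=\frac1N\sum_iV_i$. Then $\mathrm{tr}\,\Lambda V\le E$.

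Apply Theorem 3.1 to the first input, with the remaining inputs as the partner, and repeat with the resulting ensemble. This yields $\gamma_i\in\mathcal G$ with $\gamma_i\preceq V_i$ such that, for all $\alpha$,
$$\int S(\Phi_\alpha^{\otimes N}(\psi))\,d\mu\ge\sum_is_{\Phi_\alpha}(\gamma_i).$$
Apply the theorem once more, to the uniform ensemble of the states $\rho_{\gamma_i}$. It yields $\gamma\preceq V$ with $\sum_is_{\Phi_\alpha}(\gamma_i)\ge Ns_{\Phi_\alpha}(\gamma)$ for all $\alpha$.

Finally, subadditivity, concavity and (2) give $S(\Phi_\alpha^{\otimes N}(\rho))\le\sum_is_{\Phi_\alpha}(V_i)\le Ns_{\Phi_\alpha}(V)$. Subtracting proves the claim. ∎

### A.8 Proof of Theorem 5.2

Take $\gamma$ from Remark 3.2, with trivial $P$, and fix $b\ne0$. Let $\Phi_t$ be the Gaussian channel that keeps one mode with position $R(b)$ and adds classical Gaussian noise of variance $t$ to its momentum.

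The entropy of a one-mode state is at most the sum of its position and momentum entropies minus $\log2\pi$ (Frank & Lieb, 2012). As $t\to\infty$, this gives
$$S(\Phi_t(\rho))\le h_\rho(b)+\tfrac12\log(2\pi et)-\log2\pi+o(1).$$
The covariance matrix of $\Phi_t(\rho_\gamma)$ has determinant $\nu^2=t\,b^\top\gamma b+O(1)$. Hence
$$s_{\Phi_t}(\gamma)=(\nu+\tfrac12)\log(\nu+\tfrac12)-(\nu-\tfrac12)\log(\nu-\tfrac12)=1+\tfrac12\log(t\,b^\top\gamma b)+o(1).$$
The inequality $S(\Phi_t(\rho))\ge s_{\Phi_t}(\gamma)$ now gives the first claim.

For the second claim, note that $\sum_jb_jb_j^\top=\frac N2I$. By concavity of the logarithm,
$$\frac2N\sum_j\log(b_j^\top\gamma b_j)\ge\frac2N\sum_jb_j^\top(\log\gamma)\,b_j=\log\det\gamma=-\log4.$$
Therefore $\frac2N\sum_jh_\rho(b_j)\ge\log(2\pi e)-\log2$. ∎

## B. Auxiliary results

We identify a bipartite vector $\phi$ with its Hilbert–Schmidt coefficient matrix. In terms of its singular values $s_k$, put $\mathcal E(\phi)=-\sum_ks_k^2\log s_k^2$.

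For a unit vector $\psi=\sum_k\sqrt{\lambda_k}\,e_k\otimes f_k$, we complete the Schmidt vectors to orthonormal bases with a common index set, enlarging the factors if necessary. Matrix entries $\delta_{kl}$ refer to these bases. We write $\ell_k=-\log\lambda_k\in[0,\infty]$, with the convention $0\cdot\infty=0$, and define
$$K(\psi)=\sum_k\ell_k\sqrt{\lambda_k}\,e_k\otimes f_k,\qquad \mathcal D_\psi(\delta)=\limsup_{t\to0}\frac{\mathcal E(\psi+t\delta)+\mathcal E(\psi-t\delta)-2\mathcal E(\psi)}{2t^2}.$$
The matrix inequalities and derivative formulas used below are standard (Bhatia, 1997).

**Lemma B.1 (Decay of Schmidt coefficients).** *Suppose that each factor consists of at most $n$ modes and a finite-dimensional system. A unit vector $\psi$ of finite energy satisfies $\mathcal E(\psi)<\infty$ and $\|K(\psi)\|<\infty$. Every Schwartz vector is trace class.*

*Proof.* Let $\hat N$ be the photon number of the first factor. The $k$th smallest eigenvalue $\varepsilon_k$ of $1+\hat N$ is at least $ck^{1/n}$ for some $c>0$. Order the positive $\lambda_k$ decreasingly. By von Neumann's trace inequality, for $p\ge1$,
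$$\lambda_k\sum_{j\le k}\varepsilon_j^p\le\sum_j\lambda_j\varepsilon_j^p\le\langle\psi,(1+\hat N)^p\psi\rangle.$$
Thus $\lambda_k=O(k^{-1-p/n})$ whenever the right side is finite. Take $p=1$ for the first claim and $p>n$ for the second. ∎

For $\lambda_k,\lambda_l>0$, let $\beta_{kl}=(\log\lambda_k-\log\lambda_l)/(\lambda_k-\lambda_l)$, which is read as $1/\lambda_k$ when $\lambda_k=\lambda_l$. Put
$$a_{kl}=\ell_l-\lambda_k\beta_{kl}=\ell_k-\lambda_l\beta_{kl},\qquad \omega_{kl}=\sqrt{\lambda_k\lambda_l}\,\beta_{kl}=\frac{\tau_{kl}}{\sinh\tau_{kl}}.$$
If $\lambda_k\lambda_l=0$, put $a_{kl}=\min(\ell_k,\ell_l)$ and $\omega_{kl}=0$. In all cases, $0\le\omega_{kl}\le1$ and $\min(\ell_k,\ell_l)-1\le a_{kl}\le\min(\ell_k,\ell_l)$.

**Lemma B.2 (Derivatives of entanglement entropy).** *Let $\psi$ be a unit vector with $\mathcal E(\psi)<\infty$ and $\|K(\psi)\|<\infty$.*

*(a) If $\delta$ is trace class, then $\frac d{dt}\mathcal E(\psi+t\delta)\big|_{t=0}=2\,\mathrm{Re}\langle\delta,K(\psi)-\psi\rangle$.*

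*(b) If $\|\delta\|_*^2:=\sum_{kl}\big(4+\min(\ell_k,\ell_l)\big)|\delta_{kl}|^2$ is finite, then*
$$\mathcal D_\psi(\delta)=\sum_{kl}\Big[(a_{kl}-1)|\delta_{kl}|^2-\omega_{kl}\,\mathrm{Re}(\delta_{kl}\delta_{lk})\Big]. \tag{11}$$

*Proof.* Call $\delta$ *finite* if it has finitely many nonzero entries. Such a perturbation changes only a finite block of $\psi$.

**(a)** The function $f(s)=-s^2\log s^2$ is $C^1$ on $\mathbb R$. For finite $\delta$, apply the derivative formula for $\mathrm{tr}f$ to the Hermitian dilation of the block. This gives $\sum_kf'(\sqrt{\lambda_k})\,\mathrm{Re}\,\delta_{kk}$, as claimed.

Mirsky's inequality $\sum_k|s_k(\phi)-s_k(\phi')|\le\|\phi-\phi'\|_1$ shows that $\mathcal E$ is Lipschitz in trace norm near $\psi$. Finite matrices are dense in the trace class, so the formula extends to all trace-class $\delta$.

**(b)** First let $\delta$ be finite. Since $\|\delta\|_*<\infty$, the entry $\delta_{kl}$ vanishes when $\lambda_k=\lambda_l=0$. A Schur complement then shows that the block of $\psi+t\delta$ is within $O(t^2)$ of a matrix with the same rank as the block of $\psi$. The new squared singular values are therefore $O(t^4)$.

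Up to an error $O(t^4\log(1/|t|))$, we may thus replace $-x\log x$ by a smooth function $\eta$ that vanishes at $0$ and agrees with it near the positive $\lambda_k$ of the block. The linear term of $(\psi+t\delta)(\psi+t\delta)^*$ has entries $\sqrt{\lambda_l}\,\delta_{kl}+\sqrt{\lambda_k}\,\bar\delta_{lk}$. By the Daleckii–Krein formula, the coefficient of $t^2$ in the trace of $\eta$ of this matrix is
$$\sum_{kl}\Big[\big(\eta'(\lambda_k)+\lambda_l\,\eta'[\lambda_k,\lambda_l]\big)|\delta_{kl}|^2+\sqrt{\lambda_k\lambda_l}\,\eta'[\lambda_k,\lambda_l]\,\mathrm{Re}(\delta_{kl}\delta_{lk})\Big],$$
where $\eta'[\cdot,\cdot]$ is the divided difference of $\eta'$. The first coefficient is the divided difference of $x\eta'(x)$, which equals $a_{kl}-1$ unless both eigenvalues vanish. The second coefficient equals $-\omega_{kl}$. This proves (11) for finite $\delta$.

For general $\delta$, put $\theta(x)=x(5-\log x)$ and
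$$\Theta(\phi)=\mathrm{tr}\,\theta(\phi\phi^*)=\mathcal E(\phi)+5\|\phi\|^2.$$
The function $s\mapsto\theta(s^2)$ is increasing and convex on $[0,2]$. By von Neumann's trace inequality, the partial sums of singular values are convex. Weak majorization therefore shows that $\Theta$ is convex on $\{\|\phi\|\le2\}$.

Consequently, $q(\delta)=\mathcal D_\psi(\delta)+5\|\delta\|^2$ is nonnegative, convex, even and homogeneous of degree two. Hence $\sqrt q$ is subadditive.

The function $\theta$ itself is concave and nonnegative on $[0,4]$. Put $r_k=\sum_l|\delta_{kl}|^2$. Peierls' inequality in the basis $(e_k)$, followed by concavity, gives for small $t$
$$\tfrac12\big[\Theta(\psi+t\delta)+\Theta(\psi-t\delta)\big]\le\sum_k\theta(\lambda_k+t^2r_k)\le\Theta(\psi)+t^2\sum_k(4+\ell_k)r_k.$$
Thus $q(\delta)\le\sum_{kl}(4+\ell_k)|\delta_{kl}|^2$. By symmetry, the same bound holds with $\ell_l$ in place of $\ell_k$.

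Split $\delta$ into the entries with $\ell_k\le\ell_l$ and the remaining entries. Subadditivity gives $\sqrt{q(\delta)}\le2\|\delta\|_*$, and hence $\sqrt q$ is Lipschitz for $\|\cdot\|_*$. Both sides of (11) are therefore continuous in this norm, in which finite matrices are dense. ∎

**Lemma B.3 (Variation along local observables).** *Let $\psi$ be as in Lemma B.2. Let $X$ and $Y$ be self-adjoint operators on the two factors, with $\psi$ in the domains of $X^2$, $XY$ and $Y^2$. Then $\delta=(X+Y)\psi$ satisfies*
$$\mathcal D_\psi(\delta)+\|\delta\|^2-\mathrm{Re}\langle(X+Y)^2\psi,K(\psi)\rangle=-2\,\mathcal N(X,Y).$$

*Proof.* Put $u=X\psi$ and $v=Y\psi$. The entry $u_{kl}$ vanishes if $\lambda_l=0$, and $v_{kl}$ vanishes if $\lambda_k=0$. When both eigenvalues are positive, $u_{kl}=\sqrt{\lambda_l}\,x_{kl}$ and $v_{kl}=\sqrt{\lambda_k}\,y_{kl}$. Expanding $K(\psi)$ gives
$$\langle X^2\psi,K(\psi)\rangle=\sum_{kl}\ell_l|u_{kl}|^2,\qquad \langle Y^2\psi,K(\psi)\rangle=\sum_{kl}\ell_k|v_{kl}|^2,\qquad \langle XY\psi,K(\psi)\rangle=\sum_l\sum_k\ell_l\,\bar v_{kl}u_{kl}.$$
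The first two sums are finite, so $\|\delta\|_*<\infty$. The third converges absolutely, because $x$ and $y$ are Hermitian and
$$\ell_l\sqrt{\lambda_k\lambda_l}\le(1+\ell_k)\lambda_k+(1+\ell_l)\lambda_l.$$
The quantity $\mathrm{Re}\,\bar v_{kl}u_{kl}$ is symmetric in $k$ and $l$. By (11), the left side of the claim is therefore the sum over $k,l$ of
$$\Big[a_{kl}|u_{kl}+v_{kl}|^2-\ell_l|u_{kl}|^2-\ell_k|v_{kl}|^2-(\ell_k+\ell_l)\,\mathrm{Re}\,\bar v_{kl}u_{kl}\Big]-\omega_{kl}\,\mathrm{Re}(\delta_{kl}\delta_{lk}).$$
This term vanishes if $\lambda_k\lambda_l=0$. Otherwise, put
$$B_{kl}=\sqrt{\lambda_k\lambda_l}\,\big(|x_{kl}|^2+|y_{kl}|^2\big)+(\lambda_k+\lambda_l)\,\mathrm{Re}\,x_{kl}\bar y_{kl}.$$
The two expressions for $a_{kl}$ show that the square bracket equals $-\omega_{kl}B_{kl}$. Since $\delta_{lk}=\sqrt{\lambda_k}\,\bar x_{kl}+\sqrt{\lambda_l}\,\bar y_{kl}$, we also have $\mathrm{Re}(\delta_{kl}\delta_{lk})=B_{kl}$. The total is $-2\sum_{kl}\omega_{kl}B_{kl}=-2\,\mathcal N(X,Y)$. ∎
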